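\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\ol}{\overline}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}^1}
\newcommand{\PGL}{\mathrm{PGL}_2}
\renewcommand{\labelenumi}{{\rm(\roman{enumi})}}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{notation}{Notation}
\newtheorem*{remark}{Remark}

\title{Differential transcendence of solutions of first-order rational difference equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{small}
\noindent{\bf Abstract}\quad
The criterion of Tietze and S.~Nishioka for difference Riccati equations is extended to
equations $\tau y=R(y)$, where $R$ is a rational function of any degree over any
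difference-differential field of characteristic zero. In degree at least two, we classify
the equations having a transcendental, differentially algebraic solution.
As an application, a Laurent series satisfying a nonlinear Mahler equation
$f(x^\ell)=R(x,f(x))$ is shown to be rational or differentially transcendental.
We also treat substitution of a general rational function in place of $x^\ell$,
both for these equations and for linear equations of any order.
\end{small}

\section{Introduction}

Differential transcendence is now well understood for linear difference equations with
respect to the shift, the $q$-dilation and the Mahler operator. Using the Galois theory of
Hardouin and Singer \cite{HS}, Adamczewski, Dreyfus and Hardouin \cite{ADH} proved that a
series solution of such an equation lies in the base field or is differentially transcendental.
Less is known for nonlinear equations and for other operators.

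The study of difference Riccati equations goes back to Tietze \cite{Tietze}.
S.~Nishioka \cite[Theorem 9]{N} gave it the following algebraic form. Let $F$ be a field
with a derivation $D$ and an endomorphism $\tau$ such that $D\tau=s\tau D$, and suppose
that no iterate of $\tau y=1+r/y$ has an algebraic solution. Suppose also that $Dr\neq0$
and that $F$ is a function field of one variable with a place at which all the $\tau^ir$ vanish.
If the equation has a differentially algebraic solution, then some $g\in F$ satisfies
\begin{equation}\label{third}
\begin{aligned}
 &\tau^2(sr)\tau(s)s\,\tau^3g+(\tau r+1)\tau(s)s\,\tau^2g\\
 &\qquad-(\tau r+1)s\,\tau g-rg+s\tau(Dr/r)=0 .
\end{aligned}
\end{equation}
Related criteria for second-order linear equations are found in \cite{HS,ADR}.
For equations $\tau y=R(y)$ with $\deg R\geq2$, the earlier results that we know of require
$R$ to have constant coefficients. They include the theorem of Ritt \cite{Ritt} on Poincar\'e
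functions, that of Becker and Bergweiler \cite{BB} on conjugacies between rational maps, and
Bustamante's result on $\tau y=y^2+1$ (see the introduction of \cite{LS}).

In this paper we treat $\tau y=R(y)$ for $R\in F(Y)$ of any degree $d$, with no function field
or place. The main result is Theorem \ref{main}. For $d=1$, it shows that Nishioka's
additional hypotheses are unnecessary (Corollary \ref{tietze}). For $d\geq2$, it says that over an
algebraically closed $F$ a transcendental, differentially algebraic solution exists if and only
if a M\"obius change of the unknown turns the equation into one of the following:
\begin{itemize}
\item[(a)] an equation whose coefficients are constants for $D$;
\item[(b)] $\tau y=ay^m$, where the linear equation $s\tau z=mz+Da/a$ has a differentially
algebraic solution;
\item[(c)] an equation of Latt\`es type, induced by an isogeny from an elliptic curve to its transform.
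\end{itemize}
Moreover, unless $R$ is parabolic in the sense of Definition \ref{defpar}, every such solution
is a M\"obius transform of a constant.

The application concerns the operator $f(x)\mapsto f(\varphi(x))$, where $\varphi\in\C(x)$ has
degree at least two, and the two classes of equations
\[
 f(\varphi(x))=R(x,f(x)),\qquad \sum_{i=0}^n a_i(x)f(\varphi^{\circ i}(x))=b(x)
\]
with rational $R$, $a_i$ and $b$. Theorem \ref{app} and Corollary \ref{series} show that a
solution is algebraic or differentially transcendental in each of two situations:
$\varphi$ is not conjugate to a power map, a Chebyshev polynomial up to sign, or a Latt\`es map;
or $f$ is a Laurent series at a non-repelling fixed point of $\varphi$.
This extends the Mahler case of \cite{ADH} to nonlinear equations, and also to general $\varphi$.
The closest earlier work for general $\varphi$ is that of Di~Vizio, Fernandes and Mishna \cite{DFM}
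on $f(\varphi(x))=af+b$, at a fixed point whose multiplier is zero or a root of unity.
They obtain the dichotomy in several cases, including $a=1$ and $b=0$. In general they show that a
differentially algebraic solution satisfies an equation $f'=\alpha f+\beta$, and they ask whether
it must be algebraic. Corollary \ref{series} gives a positive answer for $\deg\varphi\geq2$;
their case of degree one is covered by \cite{ADH}.

The proof starts, as in \cite{Tietze,N}, from the fact that a minimal differential polynomial
divides its transform. We carry the comparison of coefficients further, until a Schwarzian
derivative appears. For constant $R$, the link between invariant projective structures and
exceptional rational maps is known from Ritt \cite{Ritt} and Casale \cite{Casale}.
Analogous exceptional families occur in the study of invariant foliations \cite{FP} and of
commuting skew products \cite{NZ}.

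\begin{notation}
All fields have characteristic zero. Adapting the terminology of \cite{N}, a \emph{DTC field}
is a field $F$ with a derivation $D$ and an endomorphism $\tau$ such that $D\tau=s\tau D$ for a
given $s\in F^\times$. A DTC overfield is required to satisfy this relation with the same $s$.
It suffices to check the relation on generators, and it persists in algebraic extensions.
Thus an algebraic closure $\ol F$, with any extension of $\tau$, is a DTC overfield.
A \emph{constant} is an element killed by $D$. An element $f$ is \emph{differentially algebraic}
over $F$ if $F(f,Df,D^2f,\dots)$ has finite transcendence degree over $F$, and
\emph{differentially transcendental} otherwise.

For $h\in F(Y)$, we write $\partial h=dh/dY$. We denote by $h\mapsto h^\tau$ and $h\mapsto h^D$
the extensions of $\tau$ and $D$ with $Y^\tau=Y$ and $Y^D=0$. Elements of $\PGL(F)$ are regarded
as rational functions of degree one. For $p\in\PP(F)$, put $z_p=Y-p$ if $p\ne\infty$ and
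$z_\infty=1/Y$, and let $v_p$ be the order at $p$. We put $\tau\infty=\infty$ and count $\infty$
as a constant point.
\end{notation}

Section \ref{normal} describes the normal forms. Section \ref{lemmas} contains lemmas on three
auxiliary equations, which are used in Section \ref{proof} to prove the main theorem.
Section \ref{application} is devoted to the application.

\section{Normal forms of rational difference equations}\label{normal}

Let $F$ be a DTC field and let $R\in F(Y)$ have degree $d\geq1$. We make $k=F(Y)$ a difference
field by $\tau h=h^\tau\circ R$. With $\rho=\partial R$, we have $\partial\tau=\rho\tau\partial$ on $k$.
The $i$-th iterate of the equation $\tau y=R(y)$ is
\[
 \tau^iy=R_i(y),\qquad R_i=R^{\tau^{i-1}}\circ\dots\circ R^\tau\circ R .
\]
Replacing the generator $Y$ of $k$ by $M(Y)$, where $M\in\PGL(F)$, replaces $R$ by
$M^\tau\circ R\circ M^{-1}$. We call this function \emph{equivalent} to $R$.

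In the rest of this section, $F$ is algebraically closed and $d\geq2$.
Let $e_p$ be the ramification index of $R$ at $p$.

\begin{definition}\label{defpar}
We call $R$ \emph{parabolic} if there is a function $\nu\colon\PP(F)\to\Z_{>0}\cup\{\infty\}$,
with finite support $\{p\mid\nu(p)\neq1\}$, such that
\begin{equation}\label{cover}
 \nu^\tau(R(p))=e_p\,\nu(p)\qquad(p\in\PP(F)).
\end{equation}
Here $\nu^\tau(\tau p)=\nu(p)$, and $\nu^\tau=1$ outside $\tau\PP(F)$.
The list of the values of $\nu$ on its support is the \emph{signature}.
\end{definition}

This property is preserved by equivalence. For $F=\C$ and $\tau=\mathrm{id}$ it is the usual notion
of a map with parabolic orbifold. Such maps are the conjugates of $Y^{\pm d}$, the conjugates of
$\pm T_d$, where $T_d(t+t^{-1})=t^d+t^{-d}$, and the Latt\`es maps \cite{MilnorL}.

\begin{proposition}\label{forms}
Let $R$ be parabolic. Then $\sum_p(1-1/\nu(p))=2$, so the signature is one of
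\[
 (\infty,\infty),\ (2,2,\infty),\ (3,3,3),\ (2,4,4),\ (2,3,6),\ (2,2,2,2).
\]
\begin{enumerate}
\item If the support is $\{0,\infty\}$, then $R=aY^{\pm d}$ with $a\in F^\times$.
Conversely, these functions are parabolic.
\item If the support has at least three points and all of them are constant, then $R$ has
constant coefficients.
\item Suppose that the support consists of $\infty$ and three distinct roots of a cubic $B\in F[Y]$.
Let $E$ and $E^\tau$ be the elliptic curves $W^2=B(Y)$ and $W^2=B^\tau(Y)$. Then $R$ lifts to
a map $E\to E^\tau$ which is an isogeny followed by translation by a $2$-torsion point.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\chi=\sum_p(1-1/\nu(p))$. By \eqref{cover} and the Riemann--Hurwitz formula,
\begin{equation}\label{RH}
 \chi=\sum_p(1-e_p)+\sum_pe_p\Bigl(1-\frac1{\nu^\tau(R(p))}\Bigr)=2-2d+d\chi .
\end{equation}
Hence $\chi=2$, which gives the list.

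(i) By \eqref{cover}, $R^{-1}\{0,\infty\}=\{0,\infty\}$. The converse is clear.

(ii) Consider the vector field $(R^D/\rho)\partial$ at a point $p$, and put $q=R(p)$.
If $q$ is not constant, then $q\neq\infty$ and $\nu^\tau(q)=1$. So $e_p=1$ and the vector field is
regular at $p$. If $q$ is constant, the vector field equals $(h^D/\partial h)\partial$, where
$h=z_q\circ R$ has order $e_p$ at $p$. We have $v_p(h^D)\geq e_p-1$, and $v_p(h^D)\geq e_p$ if $p$ is
constant. Thus the vector field is regular on $\PP$ and vanishes on the support.
Having three zeros, it is zero. Hence $R^D=0$, which means that $R$, written in lowest terms
with monic denominator, has constant coefficients.

(iii) By \eqref{cover}, $v_p(B^\tau\circ R)$ is odd exactly when $\nu(p)=2$. Hence $(B^\tau\circ R)/B$
is a square, and $R$ lifts. The image of the origin lies over $R(\infty)$. Since
$\nu^\tau(R(\infty))=2$, it is a $2$-torsion point.
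\end{proof}

\section{Lemmas}\label{lemmas}

Let $F$ be any DTC field and $d\geq1$. Let $S(M)$ denote the Schwarzian derivative of a
non-constant $M\in F(Y)$, and put
\[
 \alpha=\frac{\partial\rho}{\rho},\qquad \beta=\frac{\partial^2\rho}{\rho},\qquad
 \sigma=S(R)=\beta-\frac32\alpha^2=\partial\alpha-\frac12\alpha^2 .
\]
We study the following equations for $a,Q,\xi\in k$:
\begin{align}
 a&=\rho\,\tau a+\alpha,\tag{A}\label{A}\\
 Q&=\rho^2\tau Q+\sigma,\tag{P}\label{P}\\
 s\,\tau\xi&=\rho\,\xi+R^D.\tag{C}\label{C}
\end{align}
The first two express invariance of an affine and of a projective connection. The third says
that the derivation $\Delta h=h^D+\xi\partial h$ of $k$ satisfies $\Delta\tau=s\tau\Delta$.

\begin{lemma}\label{AP}
\begin{enumerate}
\item If \eqref{A} has a solution, so has \eqref{P}.
\item Suppose that \eqref{A} has no solution. If $b\in k$ satisfies $b=c\rho^j\tau b$ with
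$c\in F^\times$ and $j\in\Z\setminus\{0\}$, then $b=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Use $\partial\tau=\rho\tau\partial$. If $a$ solves \eqref{A}, then $\partial a-a^2/2$ solves \eqref{P}.
If $b\neq0$, then $\partial b/(jb)$ solves \eqref{A}.
\end{proof}

\begin{lemma}\label{Ppar}
Let $F$ be algebraically closed and $d\geq2$. If \eqref{P} has a solution $Q$, then $R$ is parabolic.
\end{lemma}

\begin{proof}
The operation $M^*Q=(\partial M)^2\,Q\circ M+S(M)$ is compatible with composition, and
\eqref{P} reads $Q=R^*(Q^\tau)$. At each point $p$, we use this operation to write $Q$ and $Q^\tau$
in the coordinate $z=z_p$. In the coordinates $z_p$ and $z_{R(p)}$, the Schwarzian derivative of
$R$ is $(1-e_p^2)/(2z^2)+O(1/z)$.

Let $n(p)\geq0$ be the amount by which the pole order of $Q$ at $p$ exceeds $2$, and define $n'(p)$
in the same way for $Q^\tau$. Then $n(p)=e_pn'(R(p))$. Summation gives
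$\sum n=d\sum n'=d\sum n$, so $n=0$. We may therefore write
\[
 Q=\frac{1-\Theta(p)}{2z^2}+O(1/z)
\]
at $p$, with $\Theta(p)=1$ for almost all $p$. The corresponding function $\Theta'$ for $Q^\tau$
satisfies $\Theta'(\tau p)=\tau\Theta(p)$ and equals $1$ outside $\tau\PP(F)$.
Comparison of the coefficients of $z^{-2}$ gives
\begin{equation}\label{theta}
 \Theta(p)=e_p^2\,\Theta'(R(p)).
\end{equation}
If $\Theta(p)=1/N^2$ with $N\in\Z_{>0}$, put $\nu(p)=N$. Let $T$ be the finite set of the remaining
points, and put $\nu=\infty$ on $T$. By \eqref{theta}, the relation \eqref{cover} holds for
$p\notin T$, and $R^{-1}(\tau T)\subset T$. Since $R$ is surjective, $R^{-1}(\tau T)$ has at least
$|T|$ elements. So it equals $T$, and \eqref{cover} also holds on $T$.
\end{proof}

\begin{lemma}\label{Clem}
Let $F$ be algebraically closed, $\xi$ a solution of \eqref{C}, and $\Pi\subset\PP(F)$ the set
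of poles of the vector field $\xi\partial$.
\begin{enumerate}
\item If $d=1$, then $R(\Pi)=\tau\Pi$.
\item If $d\geq2$ and $R$ is not equivalent to any $aY^{\pm d}$, then there is $M\in\PGL(F)$ such that
$\Delta M=0$ and $M^\tau\circ R\circ M^{-1}$ has constant coefficients.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\Delta'h=h^D+s\xi^\tau\partial h$. Then $\Delta'(h^\tau)=s(\Delta h)^\tau$, and \eqref{C} gives
$\Delta(h\circ R)=(\Delta'h)\circ R$. Let
\[
 \lambda(p)=\max\{0,\,1-v_p(\Delta z_p)\},
\]
and define $\lambda'$ in the same way with $\Delta'$. We have $\lambda'(\tau p)=\lambda(p)$.
Also, $\lambda(p)\geq2$ exactly when $p\in\Pi$, and then $\lambda(p)-1$ is the order of the pole.
The same holds for $\lambda'$ and $\xi^\tau\partial$.

Let $u$ be a unit at $p$, let $e\geq1$, and put $v=v_p(\Delta z_p)$. Then $v_p(\Delta u)\geq\min\{0,v\}$.
Hence the order of $\Delta(uz_p^e)$ is $e-1+v$ if $v\leq0$, and is at least $e$ if $v\geq1$.
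Taking $e=1$ shows that $\lambda(p)$ does not depend on the local parameter.
Taking $uz_p^e=z_{R(p)}\circ R$ shows that
\begin{equation}\label{lambda}
 \lambda(p)=e_p\,\lambda'(R(p)).
\end{equation}
This proves (i).

Let $d\geq2$. By \eqref{lambda}, $\lambda(p)-1\geq e_p(\lambda'(R(p))-1)$. So the number of poles of
$\xi\partial$, counted with multiplicity, is at least $d$ times that of $\xi^\tau\partial$.
These numbers are equal, and hence both are zero. Thus $\lambda$ and $\lambda'$ take only the values
$0$ and $1$. By \eqref{lambda}, the set $\Sigma=\{p\mid\lambda(p)=0\}$ contains all the critical
points of $R$, of which there are at least two, and $R^{-1}(\tau\Sigma)\subset\Sigma$.

If $|\Sigma|=2$, moving $\Sigma$ to $\{0,\infty\}$ turns $R$ into $aY^{\pm d}$, which is excluded.
So we can choose a new generator $M(Y)$ of $k$ for which $0,1,\infty\in\Sigma$.
In this coordinate $\xi\partial$ is regular and vanishes at $0,1,\infty$, so $\xi=0$.
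Then \eqref{C} gives $R^D=0$.
\end{proof}

\begin{lemma}\label{riccati}
Let $d=1$, and suppose that no iterate $\tau^iy=R_i(y)$ has a solution in $\PP(\ol F)$.
Then \eqref{A} has no solution, and every solution of \eqref{C} is a polynomial of degree at most $2$.
\end{lemma}

\begin{proof}
There is no non-empty finite set $\Sigma\subset\PP(\ol F)$ with $R(\Sigma)=\tau\Sigma$. Indeed,
$\tau c_{j+1}=R(c_j)$ would define a periodic sequence in $\Sigma$ with $\tau^jc_j=R_j(c_0)$,
and $c_0$ would solve an iterate. The assertion on \eqref{C} now follows from Lemma \ref{Clem} (i).

For $a\in F(Y)$ and $M\in\PGL(\ol F)$, put $M^*a=(\partial M)\,a\circ M+\partial^2M/\partial M$.
This operation is compatible with composition, and whether $M^*a$ has a pole at $0$ depends
only on $M(0)$. Let $\Sigma$ be the finite set of points $M(0)$ for which it has one.
It contains the finite poles of $a$. If $a$ is a polynomial, then $\Sigma$ contains $\infty$, because
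$-a(1/Y)/Y^2-2/Y$ has a pole at $0$. Thus $\Sigma\neq\emptyset$.
The equation \eqref{A} reads $a=R^*(a^\tau)$, and would give $R(\Sigma)=\tau\Sigma$.
\end{proof}

\section{Proof of Theorem}\label{proof}

\begin{theorem}\label{main}
Let $F$ be a DTC field and let $R\in F(Y)$ have degree $d\geq1$. Consider the condition
\begin{itemize}
\item[{\rm(DA)}] in some DTC overfield, $\tau y=R(y)$ has a solution which is transcendental
and differentially algebraic over $F$.
\end{itemize}
\begin{enumerate}
\item Let $d=1$, and suppose that no iterate of the equation has a solution in $\PP(\ol F)$.
Then {\rm(DA)} holds if and only if \eqref{C} has a solution $\xi\in F[Y]$ of degree at most $2$.
\item Let $d\geq2$ and let $F$ be algebraically closed. Then {\rm(DA)} holds if and only if $R$
is equivalent to one of the following:
\begin{itemize}
\item[{\rm(a)}] a function with constant coefficients;
\item[{\rm(b)}] $aY^m$, where $m=\pm d$, $a\in F^\times$, and $s\tau z=mz+Da/a$ has a differentially
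algebraic (possibly algebraic) solution in some DTC overfield;
\item[{\rm(c)}] a parabolic function of signature $(2,2,2,2)$.
\end{itemize}
\item Let $d\geq2$, let $F$ be algebraically closed, and suppose that $R$ is not parabolic.
For every solution $f$ as in {\rm(DA)}, there is $M\in\PGL(F)$ such that $M(f)$ is a constant.
\end{enumerate}
\end{theorem}

To apply (ii) and (iii) to a given solution over an arbitrary $F$, one passes to the algebraic
closure of the overfield containing it.

\begin{proof}
The ``if'' parts are Proposition \ref{converse} below. Let $f$ be as in (DA), and identify
$F(f)$ with $k$. We first prove two claims, for arbitrary $F$ and $d\geq1$.

\medskip\noindent
{\it Claim 1. If \eqref{A} has no solution, then \eqref{C} has a solution.}

\noindent
{\it Claim 2. If \eqref{P} has no solution, then $Df=\xi(f)$ for a solution $\xi$ of \eqref{C}.}
\medskip

By Lemma \ref{AP} (i), we may suppose for both claims that \eqref{A} has no solution.
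Define $D$ and $\tau$ on the polynomial ring $k[y_1,y_2,\dots]$ by
\[
 Dh=h^D+(\partial h)y_1\quad(h\in k),\qquad Dy_i=(i+1)y_{i+1},\qquad
 \tau y_i=\frac1{i!}(s^{-1}D)^iR .
\]
The substitution $y_i\mapsto D^if/i!$ commutes with $D$ and $\tau$. Give $y_i$ weight $i$ and
degree $1$. A polynomial has \emph{type} $(w,m)$ if all its monomials have weight $w$ and degree $m$.
The \emph{leading part} of a non-zero polynomial is its component of least degree among those of
greatest weight.

Put $y(t)=\sum_{i\geq1}y_it^i$. By Fa\`a di Bruno's formula, $s^i\tau y_i$ is the coefficient of $t^i$ in
\[
 \sum_{j\geq1}\frac{\partial^jR}{j!}\,y(t)^j
 =\rho\Bigl(y(t)+\frac\alpha2y(t)^2+\frac\beta6y(t)^3+\cdots\Bigr)
\]
plus terms of weight less than $i$. For $i=1$ we have exactly $s\tau y_1=\rho y_1+R^D$.
Let $E_j$ $(j\geq1)$ be the $k$-derivation defined coefficientwise by $E_jy(t)=y(t)^{j+1}$.
It preserves weight and raises degree by $j$. We have $[E_1,E_j]=(j-1)E_{j+1}$ and
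$E_1^2y(t)=2E_2y(t)$.

Write $\widehat H$ for the result of applying $\tau$ to the coefficients of $H$, which lie in $k$.
If $H$ has type $(w,m)$, then $\tau H$ has weight at most $w$. By Taylor's formula, its component of
weight $w$ is
\begin{equation}\label{expand}
 s^{-w}\rho^m\Bigl(\widehat H+\frac\alpha2E_1\widehat H
 +\Bigl(\frac\sigma6E_2+\frac{\alpha^2}8E_1^2\Bigr)\widehat H
 +(\text{terms of degree}>m+2)\Bigr).
\end{equation}
Here the operator in degree $m+2$ arises as $(\beta/6)E_2+(\alpha^2/8)(E_1^2-2E_2)$.

Let $n\geq1$ be least such that $Df,\dots,D^nf$ are algebraically dependent over $k$. The kernel of
the substitution on $k[y_1,\dots,y_n]$ is a prime ideal of height one, generated by an irreducible
polynomial $G$. It contains $\tau G$, which has the same weight as $G$ by \eqref{expand}.
Hence $\tau G\in k^\times G$. Let $G_{i,j}$ be the component of $G$ of type $(i,j)$, and let
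$G_0=G_{w,m}$ be the leading part; note that $w\geq m\geq1$. Normalize $G$ so that one coefficient of
$G_0$ is $1$. Comparing leading parts, we obtain
\begin{equation}\label{semi}
 \tau G=s^{-w}\rho^mG,\qquad \widehat G_0=G_0 .
\end{equation}
In particular, $\tau$ fixes the coefficients of $E_jG_0$ and of $\partial G_0/\partial y_1$.

\medskip
{\it Step 1: $E_1G_0=0$ and $G_{w,m+1}=0$.} The components of type $(w,m+1)$ in \eqref{semi} give
\[
 G_{w,m+1}=\rho\,\widehat G_{w,m+1}+\frac\alpha2E_1G_0 .
\]
Suppose that $E_1G_0$ has a coefficient $\kappa\neq0$, and let $b$ be the corresponding coefficient of
$G_{w,m+1}$. Then $2b/\kappa$ solves \eqref{A}, which is excluded. So $E_1G_0=0$, and then
$G_{w,m+1}=0$ by Lemma \ref{AP} (ii).

\medskip
{\it Step 2: $G_0$ involves $y_1$.} Otherwise let $i\geq2$ be the least index of a variable
occurring in $G_0$. In
\[
 E_1G_0=\sum_{l\geq i}\Bigl(\sum_{a+b=l}y_ay_b\Bigr)\frac{\partial G_0}{\partial y_l},
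\]
the terms divisible by $y_1y_{i-1}$ add up to $\epsilon\,y_1y_{i-1}\,\partial G_0/\partial y_i$,
where $\epsilon=1$ if $i=2$ and $\epsilon=2$ otherwise. This contradicts Step 1.

\medskip
{\it Step 3: proof of Claim 1.} We compare the components of weight $w-1$ in \eqref{semi}.
For $i\geq2$, the terms of weight $i-1$ in $\tau y_i$ have positive degree. Hence the contribution
of $\sum_jG_{w,j}$ to the weight $w-1$ of $\tau G$ is
\[
 s^{-w}\rho^{m-1}R^D\,\frac{\partial G_0}{\partial y_1}+(\text{terms of degree}\geq m).
\]
For $j<m-1$, we find successively that $G_{w-1,j}=s\rho^{j-m}\widehat G_{w-1,j}$, and so
$G_{w-1,j}=0$ by Lemma \ref{AP} (ii). In degree $m-1$ we then obtain
\[
 \rho\,G_{w-1,m-1}=s\,\widehat G_{w-1,m-1}+R^D\,\frac{\partial G_0}{\partial y_1}.
\]
By Step 2, $\partial G_0/\partial y_1$ has a coefficient $\kappa\neq0$. If $b$ is the corresponding
coefficient of $G_{w-1,m-1}$, then $\xi=-b/\kappa$ solves \eqref{C}.

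\medskip
{\it Step 4: proof of Claim 2.} Suppose that \eqref{P} has no solution. By Step 1, the components
of type $(w,m+2)$ in \eqref{semi} give
\[
 G_{w,m+2}=\rho^2\,\widehat G_{w,m+2}+\frac\sigma6E_2G_0 .
\]
As in Step 1, a non-zero coefficient of $E_2G_0$ would yield a solution of \eqref{P}.
Thus $E_2G_0=0$, and the commutator relations give $E_jG_0=0$ for all $j\geq1$.
Let $l$ be the greatest index of a variable in $G_0$. If $l\geq2$, then
$E_{l-1}G_0=y_1^l\,\partial G_0/\partial y_l\neq0$. Therefore $G_0=y_1^w$ and $m=w$.

Take $\xi$ from Step 3. By \eqref{C}, $\tau(y_1-\xi)=s^{-1}\rho(y_1-\xi)$. So
$H=G-(y_1-\xi)^w$ satisfies $\tau H=s^{-w}\rho^wH$. Since the degree of a monomial never exceeds its
weight, $H$ has weight less than $w$. If $H\neq0$, its leading part has a type $(w',m')$ with
$m'\leq w'<w$, and each coefficient $b$ of this part satisfies $b=s^{w-w'}\rho^{m'-w}\tau b$.
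This contradicts Lemma \ref{AP} (ii). Hence $G=(y_1-\xi)^w$ and $Df=\xi(f)$.

\medskip
We now finish the proof. The ``only if'' part of (i) follows from Lemma \ref{riccati} and Claim 1.
Let $d\geq2$ and let $F$ be algebraically closed.

Suppose that $R$ is not parabolic. By Lemma \ref{Ppar} and Claim 2, $Df=\xi(f)$ for a solution $\xi$ of
\eqref{C}. Since the functions $aY^{\pm d}$ are parabolic, Lemma \ref{Clem} (ii) applies. It shows that
we are in case (a) and that $D(M(f))=(\Delta M)(f)=0$. This also proves (iii).

Suppose that $R$ is parabolic, and apply Proposition \ref{forms}. If the support has two points,
we may suppose $R=aY^{\pm d}$; then $z=Df/f$ shows that we are in case (b). If it has three points,
we move them to $0,1,\infty$ and are in case (a). If it has four points, we are in case (c).
\end{proof}

For the converse we use the following theorem of Manin and Buium (see \cite{Buium,Marker}).
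For an elliptic curve over a differential field, the Kolchin closure of the torsion subgroup is an
irreducible differential algebraic subgroup of finite dimension, called the Manin kernel.

\begin{proposition}\label{converse}
The condition {\rm(DA)} holds whenever \eqref{C} has a solution. It also holds in each of the cases
{\rm(a)}, {\rm(b)} and {\rm(c)}.
\end{proposition}

\begin{proof}
If $\xi$ solves \eqref{C}, then $(k,\Delta,\tau)$ is a DTC overfield in which $Y$ is a solution as
required. In case (a), take $\xi=0$.

In case (b), let $U$ be a DTC overfield containing the given solution $z$. Adjoin a transcendental $f$,
and put $Df=zf$ and $\tau f=af^m$. Then $D\tau f=(Da/a+mz)\tau f=s\tau Df$, so $U(f)$ is a DTC overfield,
and $f$ is differentially algebraic over $F$.

In case (c), we may use the coordinate of Proposition \ref{forms} (iii). Let $\mathcal T\subset\PP(F)$
be the set of $Y$-coordinates of the torsion points of $E$. Both $\tau$ and the lift of $R$ map the
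torsion of $E$ onto that of $E^\tau$. Hence $\tau c_1=R(c)$ defines a finite-to-one surjection
$c\mapsto c_1$ of $\mathcal T$ onto itself.

Let $I$ be the ideal of differential polynomials over $F$ which vanish on
$\mathcal T\setminus\{\infty\}$. It is prime and non-zero by the theorem just quoted, and
$I\cap F[Y]=0$ because $\mathcal T$ is infinite. Its generic zero $f$ is thus transcendental and
differentially algebraic. Multiplying by suitable elements of $F[Y]$, we see that an element of
$F(Y)[DY,D^2Y,\dots]$ vanishes at $f$ if and only if it vanishes at all but finitely many points of
$\mathcal T$.

For a differential polynomial $H$, let $\tau H$ be obtained by applying $\tau$ to the coefficients
and replacing each $D^iY$ by $(s^{-1}D)^iR(Y)$. Then $(\tau H)(c)=\tau(H(c_1))$ whenever $c$ and $c_1$
are finite. So $H(f)=0$ if and only if $(\tau H)(f)=0$. Therefore $H(f)\mapsto(\tau H)(f)$ is well
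defined and injective. It makes $F(f,Df,\dots)$ a DTC overfield with $\tau f=R(f)$.
\end{proof}

\begin{corollary}\label{tietze}
Let $F$ be any DTC field and $r\in F^\times$. Suppose that no iterate of $\tau y=1+r/y$ has a solution
algebraic over $F$. Then this equation has a differentially algebraic solution in some DTC overfield
if and only if \eqref{third} has a solution $g\in F$.
\end{corollary}

\begin{proof}
If $\infty$ solved an iterate, so would $1$, the next term of the periodic sequence in the proof of
Lemma \ref{riccati}. Hence Theorem \ref{main} (i) applies. For $\xi=-(gY^2+bY+c)$, the equation
\eqref{C} is equivalent to
\[
 rg+s\tau(g+b+c)=0,\qquad b+s\tau(2g+b)+Dr/r=0,\qquad c+sr\,\tau g=0 .
\]
As in \cite{N}, these give $c=-sr\,\tau g$ and $b=rg-s\tau g-s\tau(sr)\tau^2g-Dr/r$, and the
remaining condition on $g$ is \eqref{third}.
\end{proof}

\begin{remark}
Parabolicity is easy to test. Let $F=\ol{\C(x)}$ with $\tau x=x+1$ or $qx$, and let $R=Y^2+c$ with
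$c\in\C(x)$ be parabolic. Then $\nu(\infty)=\infty$. The signature $(\infty,\infty)$ forces $c=0$.
For the signature $(2,2,\infty)$, the relation \eqref{cover} shows that the support is
$\{\gamma,-\gamma,\infty\}$ with $\tau\gamma=c$ and $\gamma^2=-2c$. Then $c^2=-2\tau c$, and comparing
degrees gives $c\in\{0,-2\}$. So for every other $c$, Theorem \ref{main} (iii) shows that a solution of
$\tau y=y^2+c$ which is meromorphic on $\C$ is rational or differentially transcendental.
\end{remark}

\section{Application}\label{application}

Let $\varphi\in\C(x)$ have degree $\ell\geq2$. We make $\C(x)$ a DTC field by $D=d/dx$,
$\tau h=h\circ\varphi$ and $s=D\varphi$. Parabolicity of $\varphi$ refers to the DTC field
$(\C,0,\mathrm{id})$. We shall use the following result.

\begin{lemma}[Theorem 1.2 in \cite{ADH}, Case M]\label{adh}
Let $\varphi=x^\ell$. A Puiseux series satisfying a non-trivial homogeneous linear difference equation over
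$\bigcup_n\C(x^{1/n})$ belongs to this field or is differentially transcendental over it.
\end{lemma}

The aim of this section is the following theorem.

\begin{theorem}\label{app}
Let $U$ be a DTC overfield of $\C(x)$ whose field of constants is $\C$. Suppose that either
\begin{itemize}
\item[{\rm(N)}] $\varphi$ is not parabolic, or
\item[{\rm(M)}] $\varphi=x^\ell$ and $U=\bigcup_n\C((x^{1/n}))$ with $\tau f(x)=f(x^\ell)$.
\end{itemize}
Let $f\in U$ satisfy either a linear equation $\sum_{i=0}^na_i\tau^if=b$ over $\C(x)$ with $a_n\neq0$,
or an equation $\tau f=R(f)$ with $R\in\C(x)(Y)$. Then $f$ is algebraic or differentially
transcendental over $\C(x)$.
\end{theorem}

We begin with three lemmas. The first is an abstract form of results in \cite{Ritt,BB}; a statement
of this kind is also the starting point of \cite{DFM}.

\begin{lemma}\label{base}
Suppose that $\varphi$ is not parabolic, and let $L$ be a DTC overfield of $\C(x)$ of finite
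transcendence degree. If $h\in L$ satisfies $s^N\tau h=ch$ with $N\geq1$ and $c\in\C^\times$, then $h=0$.
In particular, every element of $L$ fixed by $\tau$ is a constant.
\end{lemma}

\begin{proof}
Assume $h\neq0$. Then $a=Dh/(Nh)$ satisfies $a=s\tau a+Ds/s$. Hence adjoining a transcendental $v$ with
$Dv=av$ and $\tau v=v/s$ gives a DTC overfield. The derivation $\delta=v^{-1}D$ commutes with $\tau$,
so $(L(v),\delta,\tau)$ is a DTC overfield of $(\C,0,\mathrm{id})$, with factor $1$ in place of $s$.
In it, $x$ is a transcendental, differentially algebraic solution of $\tau y=\varphi(y)$.
Theorem \ref{main} (iii) gives $\delta x=0$, whereas $\delta x=1/v$. This proves the first assertion.
If $\tau t=t$, apply it to $h=Dt$.
\end{proof}

Let $\psi\in\C(Y)$ be parabolic, and let $N$ be a common multiple of the finite values of $\nu$.
The divisor $-N\sum_p(1-1/\nu(p))\,p$ has degree $-2N$, so it is the divisor of some $b(Y)(dY)^N$.
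By \eqref{cover}, the pull-back of this $N$-differential has the same divisor. Thus
\begin{equation}\label{eigen}
 \psi^*\bigl(b\,(dY)^N\bigr)=c\,b\,(dY)^N,\qquad c\in\C^\times .
\end{equation}

\begin{lemma}\label{curve}
Let $K=\C(X)$ be a finite DTC extension of $\C(x)$, where $X$ is a smooth projective curve.
Then $\tau=\psi^*$ for a map $\psi\colon X\to X$ of degree $\ell$, and the following hold.
\begin{enumerate}
\item If $T\subset X$ is finite and non-empty with $\psi^{-1}(T)=T$, then $X\cong\PP$ and $|T|\leq2$.
If $|T|=2$, then $\psi$ is parabolic.
\item If $\varphi$ is not parabolic, then $X\cong\PP$ and $\psi$ is not parabolic.
\item If $\varphi=x^\ell$, then $K=\C(t)$ with $t^n=x$ for some $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
The relation $x\circ\psi=\varphi\circ x$ gives $\deg\psi=\ell$. If $X$ has genus $g$, the total
ramification of $\psi$ is $(\ell-1)(2-2g)$. In particular $g\leq1$.

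(i) The map $\psi$ permutes $T$, so it is totally ramified at each point of $T$. This gives $g=0$ and
$|T|\leq2$. If $|T|=2$, then $\psi$ is conjugate to a power map.

(ii) Otherwise some non-zero $N$-differential $h\,(dx)^N$ on $X$ is an eigenvector of $\psi^*$:
take a holomorphic differential if $g=1$, and use \eqref{eigen} if $g=0$.
Then $s^N\tau h=ch$, contrary to Lemma \ref{base}.

(iii) Apply (i) to the set of zeros and poles of $x$. It shows that $X\cong\PP$ and that $x$ has
a single zero and a single pole.
\end{proof}

The second half of the next proof is modelled on the treatment of consistent systems in \cite{SS}.
It uses the standard inequality for holomorphic maps of orbifolds (see \cite{Pak}).

\begin{lemma}\label{linear}
Suppose that $\varphi$ is not parabolic. Let $L$ be a DTC overfield of $\C(x)$ which is finitely
generated as a field extension. Suppose that $y\in L$ lies in a finite-dimensional $\tau$-stable
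$\C(x)$-subspace of $L$. Then $y$ is a linear combination of elements of $\ol{\C(x)}$ whose coefficients
are constants of $\ol L$.
\end{lemma}

\begin{proof}
We may suppose $y\neq0$. Let $K=\C(X)$ be the algebraic closure of $\C(x)$ in $L$. It is a finite DTC
extension, and $L/K$ is regular. Hence $\tau L/\tau K$ is regular. Since $K/\tau K$ is algebraic,
$\tau L$ and $K$ are linearly disjoint over $\tau K$. Let $v$ be a column vector whose $r$ entries form a
basis of the $K$-span of $y,\tau y,\tau^2y,\dots$. Then $\tau v=Av$, and $A\in\mathrm{GL}_r(K)$ by
linear disjointness.

We first show that $v$ satisfies a linear differential system. The tensor product of $r+1$ copies of $L$
over $K$ is a domain on which $D$ and $\tau$ act, and $\tau$ is injective on it by the same linear
disjointness. Its fraction field is a DTC overfield of $\C(x)$ of finite transcendence degree.
Let $v^{(0)},\dots,v^{(r)}$ be the copies of $v$, and put $Z=(v^{(1)},\dots,v^{(r)})$.
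The determinant of $Z$ is the antisymmetrized tensor product of linearly independent elements,
so it is not zero. The vector $Z^{-1}v^{(0)}$ is fixed by $\tau$, and is therefore constant by
Lemma \ref{base}. Thus
\[
 Dv^{(0)}=(DZ)Z^{-1}v^{(0)} .
\]
The entries of $(DZ)Z^{-1}$ lie in the field generated by the last $r$ copies of $L$, which is linearly
disjoint from the first copy over $K$. It follows that $Dv=Bv$ with $B\in\mathrm M_r(K)$.
From $D\tau v=s\tau Dv$ we get $DA+AB=s\,\tau(B)A$. This says that $A$ is an isomorphism from the
meromorphic connection $d-B\,dx$ on $X$ to its pull-back by $\psi$.

We now show that this connection has only algebraic solutions. By Lemma \ref{curve}, $X\cong\PP$ and
$\psi$ is not parabolic. Let $e_p$ denote the ramification index of $\psi$. Let $\kappa(p)\geq0$ be the
Katz rank of the connection at $p$. It vanishes exactly when $p$ is at worst a regular singular point,
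and it is multiplied by the ramification index under pull-back (see \cite[\S11]{Katz}).
So $\kappa(p)=e_p\kappa(\psi(p))$, whence $\sum\kappa=\ell\sum\kappa$. All singularities are therefore regular.

Let $\nu(p)\in\Z_{>0}\cup\{\infty\}$ be the order of the local monodromy at $p$. This monodromy is
conjugate to the $e_p$-th power of the one at $\psi(p)$, so $\nu(\psi(p))\leq e_p\nu(p)$.
With $\chi=\sum_p(1-1/\nu(p))$, the computation \eqref{RH} now gives $\chi\geq2-2\ell+\ell\chi$, that is,
$\chi\leq2$. Equality would force $\nu(\psi(p))=e_p\nu(p)$ for all $p$, and $\psi$ would be parabolic.
Hence $\chi<2$. So either the support of $\nu$ has at most two points, or the signature is
$(2,2,n)$ with $n<\infty$, $(2,3,3)$, $(2,3,4)$ or $(2,3,5)$. In the first case the monodromy group is
cyclic, and it is finite because the signature is not $(\infty,\infty)$. In the second case it is a
quotient of a finite triangle group. A regular singular connection with finite monodromy has a
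fundamental matrix $Z_0$ with algebraic entries. The vector $Z_0^{-1}v$ is constant, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{app}]
We may suppose that $U$ is algebraically closed, since passing to $\ol U$ does not change the constants.
Put $F=\ol{\C(x)}\subset U$. Let $f$ be differentially algebraic, and let $L$ be the DTC subfield
generated by $f$ over $\C(x)$. It is generated by finitely many differentially algebraic elements
$\tau^if$ and their derivatives, so it is a finitely generated field extension.

\medskip
{\it Linear equations.} Here $1,f,\dots,\tau^{n-1}f$ span a $\tau$-stable space over $\C(x)$ which
contains $f$. So $f\in F$, by Lemma \ref{linear} in case (N) and by Lemma \ref{adh} in case (M).

From now on, let $\tau f=R(f)$ and assume $f\notin F$. Then $d=\deg R\geq1$, and we put $\rho=(\partial R)(f)$.

\medskip
{\it The case $d=1$.} If $u\neq0$ satisfies $\tau u=c\rho u$ with $c\in\C^\times$, then
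\begin{equation}\label{span}
 \text{the $\C(x)$-span of $1/u$, $f/u$, $f^2/u$ is $\tau$-stable,}
\end{equation}
because $R^i/\partial R$ is a polynomial of degree at most $2$ for $i=0,1,2$. We shall find a differentially
algebraic $u$ of this kind. On the finite-dimensional $L$-space $\Omega=\Omega_{L/\C(x)}$ of K\"ahler
differentials, define
\[
 D(a\,db)=Da\,db+a\,d(Db),\qquad \tau(a\,db)=\tau a\,d(\tau b).
\]
Then $D\tau=s\tau D$, $df\neq0$ and $\tau(df)=\rho\,df$. Since $\tau$ sends a transcendence basis of
$L/\C(x)$ to a transcendence basis, it sends a basis of $\Omega$ to a basis.

In case (N), the fraction field $L'$ of the symmetric algebra of $\Omega$ over $L$ is therefore a finitely
generated DTC overfield. Take $u=df\in L'$. By \eqref{span} and Lemma \ref{linear}, we can write
$1/u=\sum c_i\gamma_i$ and $f/u=\sum c_i\gamma_i'$, where $\gamma_i,\gamma_i'$ are algebraic over $\C(x)$ and
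the $c_i$ are constants of $\ol{L'}$ which are linearly independent over $\C$. The algebraic closure of $L$
in $\ol{L'}$ has field of constants $\C$, so the $c_i$ remain linearly independent over it.
Hence $\gamma_i'=f\gamma_i$ for all $i$, and $f$ is algebraic, a contradiction.

In case (M), put $\theta=xD$, so that $\theta\tau=\ell\tau\theta$. Let
\[
 \theta^n(df)+b_1\theta^{n-1}(df)+\dots+b_n\,df=0,\qquad b_i\in L,
\]
be the monic relation of least order $n\geq1$. Apply $\tau$ and multiply by $\ell^n/\rho$. By uniqueness of
the relation, $b_1=\ell\tau b_1+n\theta\rho/\rho$. Thus $a=-b_1/n\in L$ satisfies
\begin{equation}\label{wr}
 \ell\,\tau a=a+\theta\rho/\rho .
\end{equation}
Write $\rho=c^{-1}x^\mu(1+\varepsilon)$, where $c\in\C^\times$ and $\varepsilon$ has positive order. The
Puiseux series $u=x^{\mu/(\ell-1)}\prod_{i\geq0}(1+\tau^i\varepsilon)^{-1}$ satisfies $\tau u=c\rho u$, so
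$\theta u/u$ is also a solution of \eqref{wr}. Comparing leading terms shows that $\ell\tau\eta=\eta$ has no
non-zero solution in $U$. Hence $\theta u=au$, and $u$ is differentially algebraic. By \eqref{span} and
Lemma \ref{adh}, both $1/u$ and $f/u$ are algebraic, again a contradiction.

\medskip
Now let $d\geq2$. Since the constants of $U$ lie in $F$, Theorem \ref{main} (iii) shows that $R$ is
parabolic over $F$. Let $\nu$ be as in Definition \ref{defpar}.

\medskip
{\it The support has at least three points.} We claim that it can be moved into $\PP(\C)$. This is clear
for three points. For four points, let $j$ be the $j$-invariant of the curve $E$ in
Proposition \ref{forms} (iii), and assume $j\notin\C$. Since $E$ and $E^\tau$ are isogenous,
$\Phi_N(j,\tau j)=0$ for some modular polynomial $\Phi_N$. This polynomial is irreducible over $\C$ and has
the same degree in both variables. So $j$ and $\tau j$ have the same degree on the curve with function field
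$\C(x,j,\tau j)$. On the other hand, ratios of degrees do not change in finite extensions, and hence
\[
 \frac{\deg\tau j}{\deg\tau x}=\frac{\deg j}{\deg x},\qquad \deg\tau x=\ell\deg x .
\]
This gives $\deg\tau j=\ell\deg j$, which is impossible. So $j\in\C$, the cross-ratio of the four points
lies in $\C$, and the claim follows.

By Proposition \ref{forms} (ii), some $g=M(f)$ with $M\in\PGL(F)$ satisfies $\tau g=R_0(g)$ for a parabolic
$R_0\in\C(Y)$. Take $b$, $N$ and $c$ as in \eqref{eigen} for $R_0$. Then $h=b(g)(Dg)^N$ is not zero and
satisfies $s^N\tau h=ch$. In case (N), this contradicts Lemma \ref{base}.

In case (M), $H=b(g)(\theta g)^N$ satisfies $\tau H=c\ell^{-N}H$, which for a non-zero Puiseux series implies
$H\in\C^\times$. Let $p\in\PP(\C)$ be the value of $g$ at $x=0$, and let $\mu>0$ be the order of $z_p(g)$.
The order of $H$ is $\mu N/\nu(p)$, so $\nu(p)=\infty$. The signature is thus $(2,2,\infty)$, and we may take
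the support $\{2,-2,\infty\}$, $N=2$ and $b=1/(Y^2-4)$. Write $g=w+1/w$ with $w\in U$. Then
$(\theta w/w)^2=H$, so $w$ is a constant multiple of a rational power of $x$. Hence $f$ is algebraic,
a contradiction.

\medskip
{\it The support has two points.} By \eqref{cover}, $R$ maps the support onto its image under $\tau$.
The two points therefore generate a finite DTC extension $K_0$ of $\C(x)$. For some $M\in\PGL(K_0)$, the
element $g=M(f)$ satisfies $\tau g=ag^m$ with $a\in K_0^\times$ and $m=\pm d$. Then $z=Dg/g$ satisfies
$s\tau z=mz+Da/a$. So $K_0+K_0z$ is $\tau$-stable, and $z$ satisfies a linear difference equation over
$\C(x)$. By the linear case, $z$ is algebraic.

Apply Lemma \ref{curve} to $K=K_0(z)=\C(X)$. In both cases $X\cong\PP$, and $\omega=z\,dx$ satisfies
\[
 \psi^*\omega=m\omega+da/a .
\]
Let $n(p)\geq0$ be the amount by which the pole order of $\omega$ at $p$ exceeds $1$, and let $e_p$ be the
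ramification index of $\psi$. Then $n(p)=e_pn(\psi(p))$, and summation gives $n=0$. Moreover,
\[
 e_p\operatorname{res}_{\psi(p)}\omega=m\operatorname{res}_p\omega+v_p(a).
\]
So the finite set $T$ of points where the residue is not rational satisfies $\psi^{-1}(T)=T$.
Assume $T\neq\emptyset$. By the residue theorem, $|T|\geq2$. In case (N), this contradicts
Lemma \ref{curve} (i) and (ii). In case (M) we have $K=\C(t)$, and Lemma \ref{curve} (i) applied to
$T\cup\{0,\infty\}$ gives $T=\{0,\infty\}$. But the residue at $t=0$ is $[K:\C(x)]$ times the order of the
Puiseux series $g$, which is rational. Hence $T=\emptyset$.

Thus $\omega$ has only simple poles, with rational residues. Since $X\cong\PP$, we have $N\omega=dh/h$ for
some $N\geq1$ and $h\in K^\times$. Then $g^N/h$ is a constant and $f$ is algebraic. This last contradiction
completes the proof.
\end{proof}

\begin{corollary}\label{series}
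Let $\varphi\in\C(x)$ have degree $\ell\geq2$, with $\varphi(0)=0$. Let $f\in\C((x))$ satisfy a linear
equation or an equation $f(\varphi(x))=R(x,f(x))$ as in Theorem \ref{app}.
\begin{enumerate}
\item If $|\varphi'(0)|\leq1$, or if $\varphi$ is not parabolic, then $f$ is algebraic or differentially
transcendental over $\C(x)$.
\item If $\varphi=x^\ell$, then $f$ is rational or differentially transcendental over $\C(x)$.
\end{enumerate}
\end{corollary}

\begin{proof}
(i) If $\varphi$ is not parabolic, apply case (N) with $U=\C((x))$. Otherwise $\varphi$ is postcritically
finite, so its non-repelling fixed point $0$ is critical \cite[Corollary 14.5]{Milnor}. By \eqref{cover},
$\nu(0)=\infty$. Hence the pair $(\varphi,0)$ is conjugate to $(x^\ell,0)$ or to $(\pm T_\ell,\infty)$.
In the second case we use $\pm T_\ell(t+t^{-1})=(\pm t^\ell)+(\pm t^\ell)^{-1}$ and rescale $t$. In both
cases we obtain a non-constant $\pi\in\C(t)$ with $\pi(0)=0$ and $\varphi(\pi(t))=\pi(t^\ell)$.
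Now apply case (M) to $f(\pi(t))\in\C((t))$.

(ii) If $f$ is algebraic, it generates a finite DTC extension of $\C(x)$. By Lemma \ref{curve} (iii),
$f\in\C(x^{1/n})\cap\C((x))=\C(x)$. (This passage from algebraic to rational is due to
Keiji Nishioka \cite{KN}.)
\end{proof}

\begin{remark}
The hypothesis of (i) cannot be dropped. The map $\varphi=(1+x)^\ell-1$ is parabolic, with a repelling
fixed point at $0$, and $f=\log(1+x)$ satisfies $f(\varphi(x))=\ell f(x)$.
\end{remark}

\end{document}
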